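# The exact size of Kakeya sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kakeya maximal inequality in $\mathbb R^n$ and $\mathbb C^n$, for every $n\ge2$, with the optimal factor $(\log 1/\delta)^{(n-1)/n}$. We deduce an integral test that decides which Hausdorff measures can vanish on a Kakeya set. Over $\mathbb Z/m\mathbb Z$ we find the exact constant in the Kakeya inequality, and the order of magnitude of the rank of the point–hyperplane incidence matrix modulo prime powers.

## 1. Results

Let $\mathbb F$ be $\mathbb R$ or $\mathbb C$, let $\kappa=\dim_{\mathbb R}\mathbb F$, and let $n\ge 2$. Throughout,
$$d=n-1,\qquad p=\frac n{n-1}=1+\frac1d,$$
and implicit constants depend only on $n$.

For a unit vector $e\in\mathbb F^n$, a *segment* in direction $e$ is a set $\{c+te:t\in\mathbb F,\ |t|\le\frac12\}$. A *Kakeya set* contains a segment in every direction. A *$\delta$-tube* is the sum of a segment and $\{v\perp e:|v|\le\delta\}$. Let $M_\delta f(e)$ be the supremum of the averages of $|f|$ over the $\delta$-tubes in direction $e$.

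**Theorem 1.** For $0<\delta\le\frac12$,
$$\|M_\delta f\|_{L^n(S^{\kappa n-1})}\lesssim \Big(\log\frac1\delta\Big)^{\frac{n-1}n}\|f\|_{L^n(\mathbb F^n)}.$$
In particular, the $\delta$-neighbourhood of a Kakeya set has volume $\gtrsim(\log 1/\delta)^{-(n-1)}$.

The inequality is optimal. For $f(x)=|x|^{-\kappa}1_{\delta<|x|<1}$ and small $\delta$, we have $\|f\|_n\asymp(\log1/\delta)^{1/n}$ and $M_\delta f\gtrsim\log1/\delta$.

Let $\mathcal H^h$ denote Hausdorff measure with gauge $h$, defined using covers by balls.

**Theorem 2.** Let $h(r)=r^{\kappa n}\phi(r)$, where $\phi:(0,1]\to(0,\infty)$ is nonincreasing. If
$$\int_0^1\phi(r)^{-\frac1{n-1}}\,\frac{dr}r<\infty,$$
then every Kakeya set $K\subset\mathbb F^n$ has $\mathcal H^h(K)=\infty$. If the integral diverges, some compact Kakeya set has $\mathcal H^h(K)=0$.

For example, all Kakeya sets in $\mathbb R^n$ have positive measure for the gauge $r^n(\log\frac1r)^{n-1}(\log\log\frac1r)^\beta$ if and only if $\beta>n-1$.

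**Theorem 3.** Let $R=\mathbb Z/m\mathbb Z$ and $\mathcal P(m)=\sum_{x=1}^m\gcd(x,m)$.

(a) For each $y\in R^d$, choose a line $L_y=\{(x,a_y+xy):x\in R\}$ and a weight $w_y\ge0$. Then
$$\sum_{P\in R^n}\Big(\sum_yw_y1_{L_y}(P)\Big)^p\le\mathcal P(m)\sum_yw_y^p .$$
Equality holds when all $a_y=0$ and all $w_y=1$.

(b) If $m=\ell^k$ with $\ell$ prime, the incidence matrix of points and affine hyperplanes in $R^n$ has $\mathbb F_\ell$-rank $\asymp m^n/k^{n-1}$, uniformly in $\ell$ and $k$. Here, as in [19], the normal vector of a hyperplane must have a unit coordinate.

By Hölder's inequality, (a) shows that a subset of $(\mathbb Z/\ell^k\mathbb Z)^n$ containing a line in every direction has density at least $(1+k(1-1/\ell))^{-(n-1)}$.

### Previous results and what is new

**The plane.** In $\mathbb R^2$, Theorem 1 is due to Córdoba [9]; the formulation with $M_\delta$ is Bourgain's [6]. Keich [17] showed that the planar volume bound is attained. He placed the critical gauge between $r^2\log\frac1r$ and $r^2\log\frac1r(\log\log\frac1r)^{2+\varepsilon}$. Theorem 2 closes this gap.

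**Higher dimensions.** Wang and Zahl [23] proved that Kakeya sets in $\mathbb R^3$ have dimension 3. In October 2026, OpenAI [20] announced the local smoothing conjecture in all dimensions; see [18, 27]. This implies the real Kakeya maximal estimate with a loss $C_\varepsilon\delta^{-\varepsilon}$, which is the best earlier bound I know for $n\ge3$.

Kakeya sets with neighbourhoods of volume $\lesssim(\log1/\delta)^{-(n-1)}$ were constructed in [25, 26]. In [25], their optimality and the real case of Theorem 1 appear as consequences of the reverse Littlewood–Paley conjecture, through work of Carbery. We prove both unconditionally. Theorem 2 needs the exact power of the logarithm.

In $\mathbb C^n$, slicing by real hyperplanes turns the real maximal estimate into an $L^{2n-1}$ estimate. I know no earlier estimate at the critical exponent $n\ge3$, even with a loss $\delta^{-\varepsilon}$.

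**Finite rings.** The Kakeya conjecture modulo $m$ was proved by Dvir [13], Dhar and Dvir [12], Arsovski [2] and Dhar [10, 11]. For $m=\ell^k$, Dhar's density bound is of order $k^{-n}$. His examples, for a sequence of values of $k$, have density $\lesssim k^{-(n-1)}$. Theorem 3(a) closes this gap, and for $k=1$ it recovers the bound of Bukh and Chao [8].

The rank problem in (b) comes from [12] and was studied by Łaba and Trainor [19]. The best earlier bounds, given by Dvir [14], are $\gtrsim m^n/k^{n+2}$ and, for special $k$, $\lesssim m^n/k^{n-1}$.

### Method and credit

The proof of Theorem 3(a) counts the zeros of a determinant, using Arsovski's reduction of roots of unity modulo $\ell$. The Euclidean proof is modelled on it. We let the parameter $x$ in a family of lines $a+yx$ be a quaternion, and replace the determinant by the quaternionic Monge–Ampère energy of the slice at $x$. This energy is superharmonic on $\mathbb H=\mathbb R^4$. The logarithm appears because $\mathbb C$ has codimension two in $\mathbb H$.

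The superharmonicity is analogous to positivity results in complex analysis such as Berndtsson's [4]. Sections 2 and 4 adapt standard arguments of Bedford and Taylor [3] and inequalities of Błocki's type [5]. Beyond textbook analysis, the only outside input is Alesker's existence theorem, quoted in Section 2.

I have not had access to the text of [20] or [27]. The bibliography of [27] includes Alesker's quaternionic pluripotential theory, so the methods may well overlap. I therefore claim no priority for using that theory in this subject, or for Proposition 6. No result of those papers is used here.

## 2. The quaternionic Monge–Ampère operator

Identify $\mathbb H^d$ with $\mathbb R^{4d}$, with its real inner product. Let $R_0,R_1,R_2,R_3$ be right multiplication by $1,\mathbf i,\mathbf j,\mathbf k$. These matrices are orthogonal, and $R_1,R_2,R_3$ are antisymmetric. If $\alpha\ne\beta$, then $R_\alpha R_\beta^T=\pm R_\gamma$ for some $\gamma\ne0$.

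For a smooth real function $u$, put
$$G_u=\sum_{\alpha=0}^3R_\alpha^T(D^2u)R_\alpha .$$
This symmetric matrix commutes with each $R_\beta$. Writing $\Delta_x$ for the Laplacian in $x\in\mathbb H$, we have
$$\Delta_x\,u(a+yx)=\langle G_u(a+yx)y,y\rangle. \tag{1}$$

Call $u$ *plurisubharmonic* (psh) if $G_u\ge0$, and *strictly psh* if $G_u>0$. For strictly psh $u$, define
$$\operatorname{MA}(u)=(\det G_u)^{1/4},\qquad A_u=\operatorname{MA}(u)\,G_u^{-1}.$$
The operator $\operatorname{MA}$ is homogeneous of degree $d$. If $u=\sum_iu_i(q_i)$, then $\langle G_uy,y\rangle=\sum_i|y_i|^2\Delta u_i$, and therefore
$$\operatorname{MA}(u)=\prod_i\Delta u_i(q_i). \tag{2}$$

The matrix $G_u$ is the real form of the quaternionic Hessian $(\partial^2u/\partial\bar q_i\partial q_j)$. Each eigenvalue of that Hessian occurs four times in $G_u$, so $\operatorname{MA}(u)$ is its Moore determinant.

**Alesker's theorem** ([1, Theorem 0.1.4]; see also [24, Corollary 1.3]). *Let $\Omega\subset\mathbb H^d$ be a Euclidean ball, and let $f\in C^\infty(\overline\Omega)$ be strictly positive. There is a unique psh function $u\in C^\infty(\overline\Omega)$ with $\operatorname{MA}(u)=f$ and $u|_{\partial\Omega}=0$.*

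The solution is strictly psh on $\overline\Omega$ because $f>0$. It is subharmonic, so $u\le0$. Define the *energy* of $f$ by
$$E(f)=\int_\Omega(-u)f\ \ge 0.$$

**Lemma 4.** Let $u$ be strictly psh and $\xi$ smooth. Then:

(a) $\frac{\partial}{\partial s}\operatorname{MA}(u+s\xi)\big|_{s=0}=\operatorname{tr}(A_uD^2\xi)=\operatorname{div}(A_u\nabla\xi)$. In particular, $\operatorname{div}(A_u\nabla u)=d\cdot\operatorname{MA}(u)$.

(b) $\operatorname{div}(A_uR_\gamma\nabla\xi)=0$ for $\gamma=1,2,3$.

*Proof.* Write $G=G_u$. Since $G^{-1}$ commutes with the $R_\alpha$, we have $\frac14\operatorname{tr}(G^{-1}G_\xi)=\operatorname{tr}(G^{-1}D^2\xi)$. This is the first equality in (a).

Use real coordinates, write $G^{-1}=(G^{ik})$, and sum over repeated indices. The same identity gives
$$\partial_l\log\operatorname{MA}(u)=G^{ik}u_{ikl}.$$
On the other hand,
$$G^{ik}\partial_iG_{kl}=\sum_\alpha(R_\alpha G^{-1})_{ai}\,u_{abi}\,(R_\alpha)_{bl}=G^{ai}u_{ali}.$$
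The terms with $\alpha\neq0$ vanish because $R_\alpha G^{-1}$ is antisymmetric and $u_{abi}$ is symmetric in $a,i$. Hence
$$\partial_i(A_u)_{ij}=\operatorname{MA}(u)\big(\partial_l\log\operatorname{MA}(u)-G^{ik}\partial_iG_{kl}\big)G^{lj}=0.$$
It follows that $\operatorname{div}(A_uR_\gamma\nabla\xi)=\operatorname{tr}(A_uR_\gamma D^2\xi)$ for every $\gamma$. For $\gamma=0$ this completes (a), whose last assertion follows from homogeneity. For $\gamma\ne0$ the trace vanishes, since $A_uR_\gamma$ is antisymmetric. ∎

**Lemma 5 (comparison principle).** Let $u_1,u_2$ be smooth and strictly psh on a closed ball, with $u_1\ge u_2$ on its boundary. Then
$$\int_{\{u_1<u_2\}}\operatorname{MA}(u_2)\le\int_{\{u_1<u_2\}}\operatorname{MA}(u_1).$$

*Proof.* Put $\xi=u_2-u_1$. Let $\chi$ be smooth, nondecreasing and zero on $(-\infty,0]$. By Lemma 4(a) and integration by parts,
$$\int\chi(\xi)\big(\operatorname{MA}(u_2)-\operatorname{MA}(u_1)\big)=-\int_0^1\!\!\int\chi'(\xi)\langle A_{u_1+s\xi}\nabla\xi,\nabla\xi\rangle\,dq\,ds\le0.$$
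Now let $\chi$ increase to $1_{(0,\infty)}$. ∎

## 3. The energy of a slice is superharmonic

**Proposition 6.** Let $\nu$ be a finite positive measure with compact support in $\mathbb H^d\times\mathbb H^d$. Let $0\le\psi\in C_c^\infty(\mathbb H^d)$, and put
$$f_x(q)=\int\psi(q-a-yx)\,d\nu(a,y).$$
Suppose that $\operatorname{supp}f_x\subset\Omega$ for all $x$ in an open set $D\subset\mathbb H$. Then, for each $\varepsilon>0$, the function $x\mapsto E(f_x+\varepsilon)$ is smooth and superharmonic on $D$.

*Proof.* Let $u=u_x$ be Alesker's solution for $F=f_x+\varepsilon$.

The linearization $\operatorname{tr}(A_uD^2\,\cdot\,)$ is uniformly elliptic on $\overline\Omega$ and has no zeroth-order term. By Schauder theory [15, Theorems 6.14 and 6.19], it maps the functions in $C^{k+2,1/2}(\overline\Omega)$ with zero boundary values isomorphically onto $C^{k,1/2}(\overline\Omega)$. The inverse function theorem and uniqueness show that $u_x$ depends smoothly on $x$ in each of these spaces. We need no quantitative form of this regularity.

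Let $\partial_\alpha$ denote differentiation in the $\alpha$-th real coordinate of $x$. Put $\xi_\alpha=\partial_\alpha u$, which vanishes on $\partial\Omega$. Lemma 4(a) gives $\partial_\alpha F=\operatorname{div}(A_u\nabla\xi_\alpha)$. Integrating by parts twice,
$$\int u\,\partial_\alpha F=\int\xi_\alpha\operatorname{div}(A_u\nabla u)=d\int\xi_\alpha F.$$
Thus $\partial_\alpha\int uF=p\int u\,\partial_\alpha F$. Differentiating again and summing gives
$$-\Delta_xE(F)=p\,(I-J), \tag{3}$$
where
$$I=\int u\,\Delta_xF,\qquad J=-\sum_\alpha\int\xi_\alpha\,\partial_\alpha F=\sum_\alpha\int\langle A_u\nabla\xi_\alpha,\nabla\xi_\alpha\rangle\ge0.$$
We show that $J\le I$.

Let $\lambda$ be the image of $\psi(b)\,db\,d\nu(a,y)$ under $(a,y,b)\mapsto(a+b,y)$. For every fixed smooth function $\xi$,
$$\int\xi f_x=\int\xi(a+yx)\,d\lambda(a,y).$$
Differentiate this identity in $x$ and use (1). With $W=\sum_\alpha R_\alpha^T\nabla\xi_\alpha$, we obtain
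$$I=\int\langle G_u(a+yx)y,y\rangle\,d\lambda\ge0,\qquad J=-\int\langle W(a+yx),y\rangle\,d\lambda.$$
By Cauchy–Schwarz and the inequality $f_x\le F=\operatorname{MA}(u)$,
$$J^2\le I\int\langle G_u^{-1}W,W\rangle f_x\le I\int\langle A_uW,W\rangle.$$
Finally,
$$\int\langle A_uW,W\rangle=\sum_{\alpha,\beta}\int\langle\nabla\xi_\alpha,A_uR_\alpha R_\beta^T\nabla\xi_\beta\rangle.$$
The terms with $\alpha\ne\beta$ vanish, by integration by parts and Lemma 4(b). The remaining terms sum to $J$. Hence $J^2\le IJ$, so $J\le I$, and (3) finishes the proof. ∎

## 4. Three logarithmic estimates

Write $\|\cdot\|$ for the maximum of the absolute values of the real coordinates. Thus $\|yx\|\le2\|y\|\|x\|$ for $y\in\mathbb C^d$ and $x\in\mathbb C$. For $0<\eta\le r/2$, put
$$S(r,\eta)=\{z+w\mathbf j:\ z,w\in\mathbb C,\ \|z\|\le r,\ \|w\|\le\eta\}\subset\mathbb H.$$
Then
$$\eta^{-2}\int_{S(r,\eta)}\frac{dx'}{|x-x'|^2}\lesssim\log\frac r\eta\qquad(x\in\mathbb H), \tag{4}$$
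and the reverse inequality holds for $x\in S(r,\eta)$.

To see this, write the integral as $2\int_0^\infty|S\cap B(x,t)|\,t^{-3}dt$. We always have $|S\cap B(x,t)|\lesssim\min(t^4,t^2\eta^2,r^2\eta^2)$. If $x\in S$ and $\eta\le t\le r$, then also $|S\cap B(x,t)|\gtrsim t^2\eta^2$.

Choose a smooth $\chi$ with $1_{S(r,\eta)}\le\chi\le1_{S(2r,2\eta)}$, and let
$$U_{r,\eta}=-(2\pi\eta)^{-2}\,\chi*|\cdot|^{-2}.$$
This smooth function on $\mathbb H$ satisfies
$$\Delta U_{r,\eta}=\eta^{-2}\chi,\qquad 0\le-U_{r,\eta}\lesssim\log\frac r\eta,\qquad -U_{r,\eta}\gtrsim\log\frac r\eta\ \text{ on }S(r,\eta). \tag{5}$$

**Lemma 7 (upper bound for the energy).** Let $\Omega=B(0,R)$ contain $S(r,\eta)^d$. If $f\ge0$ is smooth and supported in $S(r,\eta)^d$, then, uniformly in $R$,
$$\limsup_{\varepsilon\to0}E(f+\varepsilon)\lesssim\eta^2\log\frac r\eta\int f^p.$$

*Proof.* Put $v=\sum_iU_{r,\eta}(q_i)+|q|^2/R^2-1$. This function is strictly psh, and $-L\le v\le0$ on $\overline\Omega$ for some $L\lesssim\log(r/\eta)$. By (2) and (5), $\operatorname{MA}(v)\ge\eta^{-2d}$ on $\operatorname{supp}f$.

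Let $u$ be Alesker's solution for $F=f+\varepsilon$. For $t>0$,
$$\{u<-2t\}\subset\{u<-t+tv/L\}\subset\{u<-t\}.$$
Lemma 5 therefore gives
$$(t/L)^d\int_{\{u<-2t\}}\operatorname{MA}(v)\le\int_{\{u<-t\}}F.$$
Integrating in $t$, we get $\int(-u)^n\operatorname{MA}(v)\lesssim L^dE(F)$. By Hölder's inequality,
$$E(F)\le\Big(\int(-u)^n\operatorname{MA}(v)\Big)^{1/n}\Big(\int F^p\operatorname{MA}(v)^{-1/d}\Big)^{1/p}.$$
Together these give $E(F)\lesssim L\int F^p\operatorname{MA}(v)^{-1/d}$. Since $\operatorname{MA}(v)$ has a positive minimum on $\overline\Omega$, we may let $\varepsilon\to0$ by dominated convergence. ∎

**Lemma 8 (local lower bound).** There are $R_0$ and $\eta_0\in(0,\frac12]$, depending only on $d$, with the following property. Let $0<\eta\le\eta_0$, $\Pi=S(2,\eta)^d$ and $B_0=B(0,R_0)$. Then $\Pi\subset B_0$, and every smooth strictly psh $u\le0$ on $\overline{B_0}$ satisfies
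$$\int_\Pi(-u)\operatorname{MA}(u)\gtrsim\log\frac1\eta\,\Big(\int_\Pi\operatorname{MA}(u)\Big)^p.$$

*Proof.* We first construct a strictly psh $v$ and a number $L\gtrsim\log(1/\eta)$ such that
$$v\ge0\text{ on }\partial B_0,\qquad v\le-L\text{ on }\Pi,\qquad\int_{B_0}\operatorname{MA}(v)\le C_0, \tag{6}$$
where $C_0$ depends only on $d$.

The function $\Delta U_{2,\eta}$ has integral $\asymp1$ and is supported in $|x|<6$. So a fixed positive multiple $U$ of $U_{2,\eta}$ has these properties, uniformly in $\eta$:

- $U\le-4$ on $|x|\le7$;
- $|U|+|\nabla U|+|D^2U|\lesssim|x|^{-2}$ on $|x|\ge7$.

Choose $R_0>7\sqrt d$ so that $U\ge-1$ on $|x|\ge R_0/\sqrt d$.

Let $\mathfrak m$ be the convolution of $\max(t_1,\dots,t_d)$ with a smooth probability density supported in $[-1,1]^d$. It is convex, nondecreasing in each variable, and within 1 of the maximum. Its first and second derivatives are bounded. It is locally independent of $t_i$ wherever $t_i<\max_lt_l-2$. Put
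$$v(q)=\mathfrak m\big(U(q_1),\dots,U(q_d)\big)+|q|^2.$$
The first term is psh by the chain rule, so $G_v\ge8\,\mathrm{Id}$. The second condition in (6) follows from (5) if $\eta_0$ is small.

At a point of $\partial B_0$, some coordinate has $U(q_l)\ge-1$. Hence $v\ge R_0^2-2>0$ there. Moreover, near that point the first term of $v$ does not depend on the coordinates with $|q_i|\le7$. It follows that $\nabla v$, $G_v$ and $A_v$ are bounded on $\partial B_0$, uniformly in $\eta$. The third condition in (6) now follows from $d\cdot\operatorname{MA}(v)=\operatorname{div}(A_v\nabla v)$ and the divergence theorem.

For $t>0$ we have $\Pi\cap\{u>-t\}\subset\{tv/L<u\}$. Lemma 5 on $B_0$ gives
$$\int_{\Pi\cap\{u>-t\}}\operatorname{MA}(u)\le C_0(t/L)^d.$$
Let $\mu=\int_\Pi\operatorname{MA}(u)$ and take $t=L(\mu/2C_0)^{1/d}$. At least half of the mass $\mu$ then lies where $-u\ge t$. Thus $\int_\Pi(-u)\operatorname{MA}(u)\ge t\mu/2\gtrsim L\mu^p$. ∎

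**Lemma 9 (averages near a plane).** If $\mathcal E\ge0$ is smooth and superharmonic on $B(0,5)\subset\mathbb H$, and $0<\tau\le\frac12$, then
$$\tau^{-2}\int_{S(1,\tau)}\mathcal E\lesssim\log\frac1\tau\cdot\mathcal E(0).$$

*Proof.* Let $\Gamma$ be the positive Green function of $B(0,4)$. On that ball,
$$\mathcal E=H+\int\Gamma(\cdot,x')\,(-\Delta\mathcal E)(x')\,dx',$$
where $H\ge0$ is harmonic. So it suffices to prove the inequality for $H$ and for each $\Gamma(\cdot,x')$.

We have $S(1,\tau)\subset B(0,2)$. Harnack's inequality handles $H$, and also $\Gamma(\cdot,x')$ for $|x'|>3$. If $|x'|\le3$, then $\Gamma(0,x')\gtrsim1$ and $\Gamma(x,x')\lesssim|x-x'|^{-2}$, so (4) applies. ∎

## 5. Proof of Theorem 1

The main estimate says that one slice of a family of lines controls the average over all nearby slices.

**Proposition 10.** Let $N\ge2$, and let $\nu$ be a finite positive measure on $\{(a,y)\in\mathbb F^d\times\mathbb F^d:\|a\|,\|y\|\le N\}$. Put
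$$\rho_x(z)=\nu\{(a,y):\|z-a-yx\|\le1\}.$$
Then
$$\int_{x\in\mathbb F,\ \|x\|\le1}\int_{\mathbb F^d}\rho_x^p\,dz\,dx\lesssim\log N\int_{\mathbb F^d}\rho_0^p\,dz.$$

*Proof for $\mathbb F=\mathbb C$.* Put $\eta=\eta_0/N$ and $\tau=\eta/(4N)$. Fix a smooth probability density $\varphi$ on $\mathbb C^d$ supported in $\|z\|\le\frac12$, and let
$$\psi(z+w\mathbf j)=\eta^{-2d}\varphi(z)\varphi(w/\eta).$$
Regard $\mathbb C^d$ as a subset of $\mathbb H^d$, and define $f_x$ as in Proposition 6. Take $\Omega=B(0,R)$ large enough to contain $S(2N,\eta)^d$, the supports of $f_x$ for $|x|\le5$, and all the balls $z+\overline{B_0}$ with $z\in\mathbb C^d$ and $\|z\|\le4N$. Then $\mathcal E_\varepsilon(x)=E(f_x+\varepsilon)$ is nonnegative and superharmonic on $B(0,5)$.

The function $f_0$ is supported in $S(2N,\eta)^d$, and $f_0(z+w\mathbf j)\lesssim\eta^{-2d}\rho_0(z)$. Since $2dp=2d+2$, Lemma 7 gives
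$$\limsup_{\varepsilon\to0}\mathcal E_\varepsilon(0)\lesssim\log N\int\rho_0^p. \tag{7}$$

Now let $x=x'+x''\mathbf j\in S(1,\tau)$. On the support of $\nu$,
$$a+yx=(a+yx')+(yx'')\mathbf j,\qquad\|yx''\|\le\eta/2.$$
If $z\in\mathbb C^d$ and $\|z-a-yx'\|\le1$, then $\psi(\cdot-a-yx)$ is supported in $z+\Pi$. Hence $\int_{z+\Pi}f_x\ge\rho_{x'}(z)$.

Let $u_x$ be Alesker's solution for $f_x+\varepsilon$. For $\|z\|\le4N$, Lemma 8 translated by $z$ gives
$$\log N\cdot\rho_{x'}(z)^p\lesssim\int_{z+\Pi}(-u_x)(f_x+\varepsilon).$$
For other $z$ we have $\rho_{x'}(z)=0$. Integrating in $z$, we obtain
$$\log N\int\rho_{x'}^p\lesssim\mathcal E_\varepsilon(x). \tag{8}$$

Integrate (8) over $S(1,\tau)$, apply Lemma 9, and then use (7). The result is
$$\log N\int_{\|x'\|\le1}\int\rho_{x'}^p\lesssim(\log N)^2\int\rho_0^p.$$
Divide by $\log N$.

*Proof for $\mathbb F=\mathbb R$.* Let $\tilde\nu$ be the image of $d\nu(a,y)\,db$, with $b\in[-3N,3N]^d$, under $(a,y,b)\mapsto(a+\mathbf ib,y)$. Let $\tilde\rho$ be the associated function on complex slices. For $t,t'\in\mathbb R$ and $z,z'\in\mathbb R^d$,
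$$\tilde\rho_{t+\mathbf it'}(z+\mathbf iz')=2^d\rho_t(z)\quad\text{if }|t'|\le1,\ \|z'\|\le N,$$
$$\tilde\rho_0(z+\mathbf iz')\le2^d\rho_0(z)\,1_{\|z'\|\le4N}.$$
Apply the complex case with $3N$ in place of $N$, and cancel the factor $N^d$. ∎

### From slices to directions

Let $g\ge0$ be a bounded measurable function supported in $\{y\in\mathbb F^d:\|y\|\le N\}$. Let $a(y)$ be measurable, with $\|a(y)\|\le N$. We claim that
$$\int_{\|x\|\le1}\int\Big(\int g(y)\,1_{\|z-a(y)-yx\|\le1/2}\,dy\Big)^pdz\,dx\lesssim\log N\int g^p. \tag{9}$$

Let $\nu$ be the image of $g(y)\,dy\,db$, with $b\in\mathbb F^d$ and $\|b\|\le\frac14$, under $(y,b)\mapsto(a(y),y+b)$. For $\|x\|\le1$, the inner integral in (9) is $\lesssim\rho_x(z)$.

Substitute $x=N+2Nx'$. Then $\|x\|\le1$ implies $\|x'\|\le1$, and the line $(a,y)$ becomes $(a+Ny,2Ny)$. Proposition 10, with $4N^2$ in place of $N$, bounds the left side of (9) by a constant times
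$$N^\kappa\log N\int\rho_N^p.$$

The condition $\|z-a(y)-N(y+b)\|\le1$ confines $b$ to a cube of side $2/N$. It also forces $\|y-z/N\|\le2$. Thus
$$\rho_N(z)\lesssim N^{-\kappa d}\int_{\|y-z/N\|\le2}g(y)\,dy.$$
By Young's inequality, $\int\rho_N^p\lesssim N^{-\kappa dp+\kappa d}\int g^p=N^{-\kappa}\int g^p$. This proves (9).

Define
$$\mathcal Mf(y)=\sup_{\|a\|\le N}\int_{\|x\|\le1}\int_{\|z-a-yx\|\le1/2}|f(x,z)|\,dz\,dx.$$
The supremum can be taken over a countable dense set, so it is attained up to a factor 2 by a measurable choice $a(y)$. Since $n$ and $p$ are conjugate, (9) and duality give
$$\int_{\|y\|\le N}(\mathcal Mf)^n\lesssim(\log N)^d\int|f|^n. \tag{10}$$

### Conclusion of the proof

For $\delta>\frac18$, Theorem 1 follows from Hölder's inequality. So let $\delta\le\frac18$ and $N=1/(4\delta)$.

Cover $\mathbb F^n$ by boundedly overlapping balls of radius $\frac14$. Tubes centred in one such ball lie in the concentric ball of radius 2. By translating and summing $n$-th powers, we may restrict to tubes whose centre $c=(c_0,c')\in\mathbb F\times\mathbb F^d$ has $|c|\le\frac14$. By permuting coordinates, we may also restrict to directions $e=(e_0,e')$ in which $e_0$ has the largest modulus.

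Put $\omega=e'/e_0$ and $a=c'-\omega c_0$. Then $\|\omega\|,\|a\|\le1$, and the tube lies in
$$\{(x,z):\|x\|\le1,\ \|z-a-\omega x\|\le2\delta\}.$$
With $\tilde f(x,z)=f(x,z/N)$, the average of $|f|$ over the tube is therefore $\lesssim\mathcal M\tilde f(N\omega)$. The image of surface measure under $e\mapsto\omega$ has bounded density. By (10),
$$\int_{\|\omega\|\le1}\mathcal M\tilde f(N\omega)^n\,d\omega\lesssim N^{-\kappa d}(\log N)^d\int|\tilde f|^n=(\log N)^d\int|f|^n.$$
This proves the maximal inequality. The volume bound follows by taking $f$ to be the indicator function of the $\delta$-neighbourhood. ∎

## 6. Proof of Theorem 2

Put $\delta_k=2^{-2^k}$. By monotonicity and Cauchy condensation, the integral in Theorem 2 and the two series
$$\sum_k\phi(4^{-k})^{-1/d},\qquad\sum_k2^k\phi(\delta_k)^{-1/d}$$
all converge or all diverge.

### The convergent case

Cover a Kakeya set by balls $B(c_i,r_i)$ with $r_i\le\delta_{k_0}$. Say that a ball has class $k$ if $\delta_{k+1}<r_i\le\delta_k$. Let $V_k$ be the union of the doubled balls of class $k$.

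For a segment in direction $e$, the fraction covered by balls of class $k$ is at most $M_{\delta_{k+1}}1_{V_k}(e)$. Hence $\sum_{k\ge k_0}M_{\delta_{k+1}}1_{V_k}\ge1$ on the sphere. Theorem 1 and Hölder's inequality give
$$1\lesssim\sum_{k\ge k_0}2^{kd/n}|V_k|^{1/n}\le\Big(\sum_{k\ge k_0}\phi(\delta_k)|V_k|\Big)^{1/n}\Big(\sum_{k\ge k_0}2^k\phi(\delta_k)^{-1/d}\Big)^{d/n}.$$
Since $\phi$ is nonincreasing, the first sum on the right is $\lesssim\sum_ih(r_i)$. The second tends to 0 as $k_0\to\infty$. Therefore $\mathcal H^h(K)=\infty$.

### The divergent case

We use a digit construction of the kind due to Sawyer [21] and Keich [17], with step sizes adapted to $\phi$. For $k\ge1$ put
$$t_k=\phi(4^{-k})^{-1/d},\qquad T_k=t_1+\dots+t_k,\qquad s_k=t_k/T_k.$$
Then $T_k\to\infty$. The $s_k$ are nonincreasing and at most 1, and $\sum s_k=\infty$ by the Abel–Dini theorem. Let $\Lambda=\{k:s_k\ge2^{-k}\}$. We still have $\sum_{k\in\Lambda}s_k=\infty$.

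Let $Q=[0,1]^\kappa\subset\mathbb F$. Fix a 1-periodic surjection $\gamma:\mathbb R\to Q$ that is Hölder continuous of exponent $1/\kappa$. For $\kappa=1$ use a zigzag, and for $\kappa=2$ use the Hilbert curve traversed forwards and backwards. Put
$$\theta_i=\sum_{k\in\Lambda,\ k<i}s_k,\qquad x_i=\gamma(\theta_i),$$
$$K_0=\Big\{\Big(x,\ \sum_{i\ge1}2^{-i}\epsilon_i(x-x_i)\Big):\ x\in Q,\ \epsilon_i\in\{0,1\}^{\kappa d}\subset\mathbb F^d\Big\}.$$
This compact set contains a segment of every slope $y=\sum2^{-i}\epsilon_i\in Q^d$. A finite union of orthogonal or unitary images of $K_0$ is therefore a Kakeya set. It remains to show that $\mathcal H^h(K_0)=0$.

For $k\in\Lambda$, let $X_k=\gamma([\theta_k,\theta_k+s_k])$ and $r_k=2^{-k}s_k^{1/\kappa}$. Note that $4^{-k}\le r_k\le2^{-k}$. If $x\in X_k$ and $i>k$, then $|x-x_i|\lesssim(i-k)s_k^{1/\kappa}$. So the digits with $i>k$ contribute $O(r_k)$.

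The first $k$ digits determine one of $2^{\kappa dk}$ lines of bounded slope, and $X_k$ has diameter $O(2^kr_k)$. The part of $K_0$ above $X_k$ is thus covered by $O(2^{\kappa nk})$ balls of radius $r_k$. Their total $h$-cost is at most a constant times
$$2^{\kappa nk}h(r_k)=s_k^n\phi(r_k)\le s_k^nt_k^{-d}=s_kT_k^{-d}.$$

Given $k_0$, choose $k_1$ so that the sum of the $s_k$ over $\Lambda\cap[k_0,k_1]$ lies in $[1,2]$. The corresponding sets $X_k$ cover $Q$. We obtain a cover of $K_0$ by balls of radius at most $2^{-k_0}$, with total cost $O(T_{k_0}^{-d})$. This tends to 0. ∎

## 7. Proof of Theorem 3

Suppose first that $m=\ell^k$, and represent residues by $0,\dots,m-1$. Put
$$P_b(Z)=\prod_{0\le i<b}\big(Z-t^{\,i\bmod m}\big)\in\mathbb Z[t,Z].$$
For $b\in\mathbb Z_{\ge0}^d$, put $P_b(Z)=\prod_jP_{b_j}(Z_j)$. For distinct residues $y,i$, the polynomial $t^y-t^i\in\mathbb F_\ell[t]$ vanishes at $t=1$ to order exactly $\gcd(y-i,m)$.

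### Part (a)

Let $\Phi(s)$ be the least value of $\sum_{\alpha\in A}|\alpha|$ over sets $A\subset\mathbb Z_{\ge0}^d$ of size $s$. Counting lattice points in a simplex gives $\Phi(s)\sim c_ds^p$ as $s\to\infty$, with $c_d>0$. Given integers $s_y\ge0$, choose minimizing sets $A_y$ of size $s_y$. Put $s(P)=\sum_ys_y1_{L_y}(P)$.

Let $\zeta=e^{2\pi \mathbf i/m}$, and let $\partial^{[\alpha]}=\partial_Z^\alpha/\alpha!$. Form the square matrix indexed by the pairs $(y,\alpha)$ with $\alpha\in A_y$, whose entry in row $(y,\alpha)$ and column $(y',\alpha')$ is
$$\big(\partial^{[\alpha]}P_{m\alpha'+y'}\big)(\zeta^{a_y}t^y).$$
Powers are taken coordinatewise. Let $\mathcal D(t)\in\mathbb Z[\zeta][t]$ be its determinant.

*Upper bound for the zeros.* Apply the homomorphism $\mathbb Z[\zeta]\to\mathbb F_\ell$ with $\zeta\mapsto1$. An entry then vanishes unless $m\alpha'+y'\le m\alpha+y$ coordinatewise, so the reduced matrix is triangular in a suitable order. Its diagonal entries are
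$$\prod_{j=1}^d\ \prod_{\substack{0\le i<m\alpha_j+y_j\\ i\not\equiv y_j\ (m)}}\big(t^{y_j}-t^{\,i\bmod m}\big).$$
Each is nonzero and vanishes at $1$ to order at most $(\mathcal P(m)-m)(|\alpha|+d)$. In particular, $\mathcal D\ne0$. Each monic factor $t-\zeta^x$ of $\mathcal D$ reduces to $t-1$, so
$$\sum_{x\in R}\operatorname{ord}_{\zeta^x}\mathcal D\le(\mathcal P(m)-m)\sum_y\big(\Phi(s_y)+d\,s_y\big). \tag{11}$$

*Lower bound for the zeros.* Fix $x\in R$, and let $z=a_y+xy$. By Taylor's formula, row $(y,\alpha)$ equals
$$\sum_{\beta\ge\alpha}\binom\beta\alpha(\zeta^{a_y}t^y-\zeta^z)^{\beta-\alpha}\,\mathbf r_{z,\beta},$$
where $\mathbf r_{z,\beta}$ is the row with entries $(\partial^{[\beta]}P_{m\alpha'+y'})(\zeta^z)$. The coefficient of $\mathbf r_{z,\beta}$ is divisible by $(t-\zeta^x)^{|\beta|-|\alpha|}$.

Expand the determinant multilinearly. In a nonzero term, the $s(x,z)$ rows belonging to the same $z$ use distinct $\beta$. Hence
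$$\operatorname{ord}_{\zeta^x}\mathcal D\ge\sum_z\Phi(s(x,z))-\sum_y\Phi(s_y).$$
Sum over $x$ and compare with (11):
$$\sum_P\Phi(s(P))\le\mathcal P(m)\sum_y\Phi(s_y)+d\,\mathcal P(m)\sum_ys_y.$$
Take $s_y=\lfloor Tw_y\rfloor$, divide by $c_dT^p$, and let $T\to\infty$. This proves the inequality for prime powers.

*General moduli.* By duality, the inequality for all choices of lines says that the operator
$$\mathcal M_mf(y)=\max_a\sum_x|f(x,a+xy)|$$
has norm at most $\mathcal P(m)^{1/p}$ from $L^n$ to $L^n$, with counting measures. For coprime $m_1,m_2$, the Chinese remainder theorem gives $\mathcal M_{m_1m_2}f\le\mathcal M_{m_1}\mathcal M_{m_2}f$, where each operator acts on its own variables. The bounds multiply by Fubini's theorem, and $\mathcal P$ is multiplicative. The inequality follows for every $m$.

*Equality.* Take $a_y=0$ and $w_y=1$, and put $g=\gcd(x,m)$. The slice at $x$ has $(m/g)^d$ points of multiplicity $g^d$, so it contributes $m^dg$. The total is $m^d\mathcal P(m)$. ∎

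### Part (b)

We use the Vandermonde matrix from Arsovski's work (see [2, 10]) and compute the full dimension of its image.

Let $r$ be the rank obtained from the hyperplanes $x+\langle y,z\rangle=c$ alone. Every hyperplane has this form after a permutation of coordinates, so the full rank lies between $r$ and $nr$.

Let $\mathcal A=\mathbb F_\ell[t]/(t^m-1)=\mathbb F_\ell[t]/(t-1)^m$. Identify the incidence vector of the point $(x,z)$ with $(t^{x+\langle y,z\rangle})_y\in\mathcal A^{m^d}$. Then $r$ is the $\mathbb F_\ell$-dimension of the $\mathcal A$-span of the columns of $V^{\otimes d}$, where $V=(t^{yz})_{0\le y,z<m}$.

Replacing the monomials $Z^z$ by $P_z(Z)$ is a unitriangular column operation. Moreover $P_z(t^y)=\binom yz_tP_z(t^z)$, and the Gaussian binomial coefficients $\binom yz_t$ form a unitriangular matrix over $\mathbb Z[t]$. So $V$ is equivalent to the diagonal matrix with entries $P_z(t^z)$. These vanish at $t=1$ to order
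$$v(z)=\sum_{i=1}^z\gcd(i,m)=z+\sum_{j=1}^{k-1}(\ell^j-\ell^{j-1})\lfloor z/\ell^j\rfloor.$$
Consequently,
$$r=\sum_{0\le z_1,\dots,z_d<m}\big(m-v(z_1)-\dots-v(z_d)\big)_+. \tag{12}$$

For $1\le z<m$ we have $\frac14z\log_\ell z\le v(z)\le kz$. The terms of (12) with all $z_i\le m/(2dk)$ are at least $m/2$, so $r\gtrsim m^n/k^d$. Conversely, $v(z)<m$ forces $z\le\max(\sqrt m,8m/k)\lesssim m/k$. Thus (12) has $O((m/k)^d)$ nonzero terms, and $r\lesssim m^n/k^d$. ∎

## References

For further background on the Kakeya problem, see [7, 16, 22].

1. S. Alesker, *Quaternionic Monge–Ampère equations*, J. Geom. Anal. 13 (2003); arXiv:math/0208005.
2. B. Arsovski, *The p-adic Kakeya conjecture*, J. Amer. Math. Soc. 37 (2024); arXiv:2108.03750.
3. E. Bedford and B. A. Taylor, *A new capacity for plurisubharmonic functions*, Acta Math. 149 (1982).
4. B. Berndtsson, *Curvature of vector bundles associated to holomorphic fibrations*, Ann. of Math. 169 (2009).
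5. Z. Błocki, *Estimates for the complex Monge–Ampère operator*, Bull. Polish Acad. Sci. Math. 41 (1993).
6. J. Bourgain, *Besicovitch type maximal operators and applications to Fourier analysis*, Geom. Funct. Anal. 1 (1991).
7. L. Guth, *The Kakeya conjecture in $\mathbb R^3$, after Hong Wang and Joshua Zahl*, Séminaire Bourbaki, no. 1251 (2026).
8. B. Bukh and T.-W. Chao, *Sharp density bounds on the finite field Kakeya problem*, Discrete Analysis (2021).
9. A. Córdoba, *The Kakeya maximal function and the spherical summation multipliers*, Amer. J. Math. 99 (1977).
10. M. Dhar, *The Kakeya set conjecture for $\mathbb Z/N\mathbb Z$ for general $N$*, arXiv:2110.14889.
11. M. Dhar, *Maximal and $(m,\epsilon)$-Kakeya bounds over $\mathbb Z/N\mathbb Z$ for general $N$*, arXiv:2209.11443.
12. M. Dhar and Z. Dvir, *Proof of the Kakeya set conjecture over rings of integers modulo square-free $N$*, Combinatorial Theory 1 (2021).
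13. Z. Dvir, *On the size of Kakeya sets in finite fields*, J. Amer. Math. Soc. 22 (2009).
14. Z. Dvir, *Rank of incidence matrices over integers modulo a prime power*, arXiv:2604.25822.
15. D. Gilbarg and N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.
16. J. Hickman and J. Wright, *The Fourier restriction and Kakeya problems over rings of integers modulo $N$*, Discrete Analysis (2018).
17. U. Keich, *On $L^p$ bounds for Kakeya maximal functions and the Minkowski dimension in $\mathbb R^2$*, Bull. London Math. Soc. 31 (1999).
18. N. Kulkarni, *A Kakeya estimate for sticky sets using a planebrush*, arXiv:2611.41538.
19. I. Łaba and C. Trainor, *Generalized polynomials and hyperplane functions in $(\mathbb Z/p^k\mathbb Z)^n$*, arXiv:2403.05719.
20. OpenAI, *Local smoothing for the Euclidean wave equation*, preprint, October 25, 2026.
21. E. Sawyer, *Families of plane curves having translates in a set of measure zero*, Mathematika 34 (1987).
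22. T. Wolff, *Recent work connected with the Kakeya problem*, in Prospects in Mathematics, Amer. Math. Soc., 1999.
23. H. Wang and J. Zahl, *Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions*, arXiv:2502.17655.
24. J. Zhu, *Dirichlet problem of quaternionic Monge–Ampère equations*, arXiv:1403.3197.
25. *A construction of Kakeya sets in arbitrary dimension*, arXiv:2607.14824.
26. *On the measure of neighborhoods of Kakeya and truncated Nikodym sets*, arXiv:2611.30622.
27. *OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective*, arXiv:2611.30274.
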